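\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pdh}{dh}
\DeclareMathOperator{\wdh}{w.dh}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\newcommand*{\Ptens}{\mathbin{\widehat\otimes}}
\newcommand*{\CC}{\mathbb C}
\newcommand*{\DD}{\mathbb D}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\cO}{\mathscr O}
\newcommand*{\cP}{\mathscr P}
\newcommand*{\cK}{\mathscr K}
\newcommand*{\cN}{\mathscr N}
\newcommand*{\eps}{\varepsilon}
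\newcommand*{\dbar}{\bar\partial}

\begin{document}
\title[Projective dimensions over Stein algebras]{Projective dimensions of modules of holomorphic functions and a problem of Helemskii}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46M18; secondary 46H25, 46E25, 46A35, 32E10, 16E10}
\begin{abstract}
We construct a bounded domain of holomorphy $G\subset\CC^2$ such that the Fr\'echet algebra $\cO(G)$ has infinite global dimension and infinite bidimension. This answers a question of A.~Ya.~Helemskii in the negative. For a closed submanifold $Y$ of any Stein manifold $X$, we show that the projective dimension of $\cO(Y)$ over $\cO(X)$ equals the codimension of $Y$ if and only if the Forster resolutions of $\cO(Y)$ are admissible. If $X$ is of Liouville type, this happens exactly when $Y$ is of Liouville type. If $\cO(X)$ has a Schauder basis, it happens exactly when there is a continuous linear extension operator $\cO(Y)\to\cO(X)$, and Helemskii's question has a positive answer for $X$. As a consequence, $\cO(G)$ has no Schauder basis.
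\end{abstract}
\maketitle

\section{Introduction}

The starting point of this paper is the formula
\begin{equation}
\label{motiv}
\pdh_{\cO(X)}\cO(Y)=\codim_X Y,
\end{equation}
in which $\pdh$ denotes the projective homological dimension. It is classical for the algebras of regular functions on nonsingular affine varieties $Y\subset X$. A.~Yu.~Pirkovskii \cite{Pir} studied it in the setting of Topological Homology \cite{X1}, for a closed submanifold $Y$ of a Stein manifold $X$ and for the Fr\'echet algebras of holomorphic functions. He proved that the weak dimension of $\cO(Y)$ is always the codimension, and that \eqref{motiv} holds if $X$ and $Y$ are both of Liouville type. For $X$ of Liouville type and $Y$ hyperconvex, he found that the left-hand side of \eqref{motiv} is $\dim X$.

The most important case of \eqref{motiv} is that of the diagonal in $X\times X$, where the left-hand side is the bidimension $\db\cO(X)$. The bidimension dominates the global dimension $\dg\cO(X)$. A.~Ya.~Helemskii \cite{X31} (see also \cite[Problem 6.6]{Pir}) asked whether either of the equalities
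\begin{equation}
\label{Hel}
\dg\cO(X)=\dim X,\qquad \db\cO(X)=\dim X
\end{equation}
holds for all Stein manifolds. Both are known for products of plane domains \cite{Taylor} and for manifolds of Liouville type \cite{Pir}. To our knowledge, it was not known whether these dimensions are always finite. Our aim is to find out when \eqref{motiv} holds and to settle Helemskii's problem.

In Section~\ref{sect:crit} we prove, for arbitrary $X$ and $Y$, that \eqref{motiv} is equivalent to the admissibility of the Forster resolutions of $\cO(Y)$. In particular, for $X$ of Liouville type, the sufficient condition of \cite{Pir} turns out to be necessary: \eqref{motiv} holds if and only if $Y$ is of Liouville type.

In Section~\ref{sect:basis} we replace the Liouville property of $X$ by the weaker assumption that $\cO(X)$ has a Schauder basis. This covers, for instance, all hyperconvex Stein manifolds. We show that \eqref{motiv} is then equivalent to the existence of a continuous linear extension operator $\cO(Y)\to\cO(X)$, and we deduce \eqref{Hel}. Splitting problems of this kind go back to B.~S.~Mityagin and G.~M.~Henkin \cite{MH}.

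Section~\ref{sect:counter} contains our main result. We construct a bounded pseudoconvex Hartogs domain $G\subset\CC^2$ such that
\[
\dg\cO(G)=\db\cO(G)=\infty .
\]
It follows that both equalities \eqref{Hel}, which are true in dimension one, can fail in every higher dimension. Moreover, the left-hand side of \eqref{motiv} is infinite for a hyperplane section of $G\times G$. Together with Section~\ref{sect:basis}, this shows that $\cO(G)$ has no Schauder basis. Whether the space of holomorphic functions on a complex manifold always has a basis is recorded as an open question in \cite{AD}.

Some of our tools are borrowed. In Section~\ref{sect:basis} we combine a resolution with $L^2$ estimates for $\dbar$, as L.~H\"ormander did in \cite{Hor}, and we use the homotopy formalism of M.~Andersson and E.~Wulcan \cite{AW}. Hartogs domains defined by potentials of many small masses are familiar from N.~Sibony's example \cite{Sib}. The idea of testing one operator against several successively chosen norms comes from the construction of nuclear spaces without bases by N.~M.~Zobin and B.~S.~Mityagin \cite{ZM}.

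\section{Preliminaries}
\label{sect:prelim}

We use the terminology of \cite{X1,Pir}. Manifolds are connected, $\DD$ is the open unit disc, and $\|\cdot\|_K$ is the supremum norm over a set $K$.

Let $A$ be a unital Fr\'echet algebra. A complex of Fr\'echet $A$-modules is {\em admissible} if it has a continuous linear contracting homotopy. The {\em projective} modules are the direct summands of the modules $A\Ptens E$, where $E$ is a Fr\'echet space. The number $\pdh_A M$ is the least length of an admissible resolution of $M$ by projective modules. We put $\dg A=\sup_M\pdh_A M$ and $\db A=\pdh_{A\Ptens A^{\mathrm{op}}}A$. One always has $\dg A\le\db A$.

The {\em bar resolution} of $M$ is the admissible projective resolution with terms $B_j=A^{\Ptens(j+1)}\Ptens M$ and differential
\[
\partial(x_0\otimes\dots\otimes x_{j+1})=\sum_{i=0}^{j}(-1)^i x_0\otimes\dots\otimes x_ix_{i+1}\otimes\dots\otimes x_{j+1}.
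\]
If $m\ge1$ and $\pdh_A M\le m$, then $\Ker(B_{m-1}\to B_{m-2})$ is projective (here $B_{-1}=M$). The usual comparison theorem holds for maps from complexes of projective modules to admissible resolutions. In particular, any two admissible projective resolutions of $M$ are homotopy equivalent. For these facts see \cite[Chapter III]{X1}.

The functor $\Tor$ can be computed from any exact resolution by nuclear projective modules, admissible or not \cite[3.1.13]{EP}. Applying this to resolutions of the zero module gives the following.

\begin{lemma}
\label{lemma:nucl}
An exact nonnegative chain complex of nuclear projective Fr\'echet $A$-modules remains exact after applying $N\Ptens_A(-)$, for every right Fr\'echet $A$-module $N$.
\end{lemma}

Now let $X$ be a Stein manifold, let $A=\cO(X)$, and let $Y\subset X$ be a closed submanifold of codimension $m$. A {\em Forster resolution} of $\cO(Y)$ is an exact sequence
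\begin{equation}
\label{For}
0\leftarrow\cO(Y)\leftarrow P_0\xleftarrow{d}P_1\xleftarrow{d}\cdots\xleftarrow{d}P_m\leftarrow0
\end{equation}
obtained by taking global sections of a resolution $\cP$ of $\cO_Y$ by holomorphic vector bundles on $X$. Such resolutions exist, and each $P_i$ is a direct summand of some $A^r$; see \cite{For} and \cite[Section 3]{Pir}. Hence every $A$-linear map from $P_i$ to a Fr\'echet module is continuous.

Put $P_i^*=\operatorname{Hom}_A(P_i,A)$. By the local Koszul description of $\cO_Y$ and Cartan's Theorem B, the module
\[
\Lambda=\Coker(P_{m-1}^*\to P_m^*)
\]
is the module of sections of a line bundle on $Y$, namely the determinant of the normal bundle (cf.\ \cite[III.7.2]{RD}). We will also use \cite[Theorem 3.10]{Pir}:
\begin{equation}
\label{lower}
\pdh_{\cO(X)}\cO(Y)\ge\wdh_{\cO(X)}\cO(Y)=m.
\end{equation}
An {\em extension operator} for $Y\subset X$ is a continuous linear right inverse of the restriction map $\cO(X)\to\cO(Y)$.

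A manifold is of {\em Liouville type} if all plurisubharmonic functions on it that are bounded above are constant. It is {\em hyperconvex} if it has a negative plurisubharmonic exhaustion function. For a Stein manifold $X$ of dimension $n$, the space $\cO(X)$ always has Vogt's property $(\Omega)$. It has property $(DN)$, which passes to subspaces, if and only if $X$ is of Liouville type (Zakharyuta, Vogt, Aytuna; see \cite[Section 4]{Pir} and \cite[Proposition 1]{AS}). As a Fr\'echet space, $\cO(X)$ is isomorphic to $\cO(\CC^n)$ if $X$ is of Liouville type \cite{AKT}, and to $\cO(\DD^n)$ if $X$ is hyperconvex \cite{Zah,Ayt}. In both cases it has a Schauder basis.

\section{Admissibility of Forster resolutions and projective dimension}
\label{sect:crit}

\begin{theorem}
\label{thm:crit}
Let $Y$ be a closed submanifold of a Stein manifold $X$. The following conditions are equivalent:
\begin{enumerate}
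\item[(i)] $\pdh_{\cO(X)}\cO(Y)=\codim_XY$;
\item[(ii)] every Forster resolution of $\cO(Y)$ is admissible;
\item[(iii)] some Forster resolution of $\cO(Y)$ is admissible.
\end{enumerate}
If they hold, then there exists an extension operator for $Y\subset X$.
\end{theorem}
\begin{proof}
Clearly (ii) implies (iii), and (iii) implies (i) by \eqref{lower}. The map $P_0\to\cO(Y)$ factors through the restriction map, so (iii) yields an extension operator.

Assume (i). Put $A=\cO(X)$, $M=\cO(Y)$ and $m=\codim_XY$; we may suppose that $m\ge1$. Let $P$ be a Forster resolution. Let $Q$ be the truncated bar resolution of $M$, that is, $Q_i=B_i$ for $i<m$, $Q_m=\Ker(B_{m-1}\to B_{m-2})$, and $Q_i=0$ for $i>m$. It is admissible, and its terms are nuclear and projective. We will construct a chain map $Q\to P$ over $1_M$.

The total complex $P\Ptens_AQ$ consists of projective modules, and the multiplication of $M$ gives it an augmentation to $M$. Hence there is a chain map $\mu\colon P\Ptens_AQ\to Q$ over $1_M$. Put $q_0=1\otimes1\in Q_0$. Then $\alpha(x)=\mu(x\otimes q_0)$ is a chain map $P\to Q$ over $1_M$.

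Since $Q_m$ is projective, there is a morphism $\iota\colon Q_m\to A\Ptens Q_m$ having an $A$-linear left inverse. As a subspace of $\cO(X^m\times Y)$, the space $Q_m$ has a continuous norm. Let $E$ be the Banach space of linear functionals on $Q_m$ that are bounded in this norm. For $\xi\in E$ put $\hat\xi=(1\otimes\xi)\iota\colon Q_m\to A$, and let $s_\xi\in\Lambda$ be the class of $\hat\xi\alpha_m\in P_m^*$.

Fix $y\in Y$, let $\CC_y$ be the corresponding one-dimensional module, and write $N(y)=\CC_y\Ptens_AN$. The space $H_m(P(y))\subset P_m(y)$ is dual to the line $\Lambda(y)$. By Lemma~\ref{lemma:nucl}, applied to the cone of $\alpha$, the map $\alpha_m(y)$ is injective on this space. The map $\iota(y)\colon Q_m(y)\to Q_m$ is injective too. So a generator of $H_m(P(y))$ is sent to a nonzero vector $v_y\in Q_m$, and $s_\xi(y)=0$ if and only if $\xi(v_y)=0$. Thus the condition $s_\xi(y)=0$ defines a proper closed subspace of $E$.

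By Baire's theorem, for any countable subset of $Y$ some $s_\xi$ vanishes at none of its points. Given finitely many sections $s_\xi$, we may therefore add one that vanishes identically on no irreducible component of their common zero set. This lowers the dimension of that set. After finitely many steps we obtain $\xi_1,\dots,\xi_k$ such that the $s_{\xi_j}$ have no common zeros. By Theorem B there are morphisms $\theta_j\colon\Lambda\to M$ with $\sum_j\theta_j(s_{\xi_j})=1$.

As $Q_{m+1}=0$, the morphism $\hat\xi_j\mu\colon(P\Ptens_AQ)_m\to A$ vanishes on boundaries. Hence, with suitable signs (plus for $i=0$), the maps
\[
\beta^j_i\colon Q_i\to P_{m-i}^*,\qquad \beta^j_i(q)(x)=\pm\hat\xi_j\mu(x\otimes q),
\]
form a chain map $\beta^j\colon Q\to P^*_{m-\bullet}$. The induced map $M\to\Lambda$ takes $1$ to $s_{\xi_j}$. The modules $P_i^*$ are finitely generated and projective in the algebraic sense, so $\theta_j$ lifts to a chain map $\tilde\theta_j\colon P^*_{m-\bullet}\to P$. The chain map $\beta=\sum_j\tilde\theta_j\beta^j\colon Q\to P$ induces an endomorphism of the cyclic module $M$ that fixes $1$. This endomorphism is the identity.

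By the algebraic comparison theorem, $1-\beta\alpha=d\tau+\tau d$ for an $A$-linear, hence continuous, homotopy $\tau$ on $P$. If $\sigma$ is a continuous contracting homotopy of $Q\to M\to0$, then $\beta\sigma\alpha+\tau$ is one for \eqref{For}. This proves (ii).
\end{proof}

\begin{corollary}
\label{cor:Liouv}
Let $X$ be a Stein manifold of Liouville type, and let $Y\subset X$ be a closed submanifold. Then $\pdh_{\cO(X)}\cO(Y)=\codim_XY$ if and only if $Y$ is of Liouville type. If $Y$ is a curve which is not of Liouville type, then $\pdh_{\cO(X)}\cO(Y)=\dim X$.
\end{corollary}
\begin{proof}
The ``if'' part is \cite[Theorem 4.3]{Pir}. Conversely, an extension operator embeds $\cO(Y)$ into $\cO(X)$, so $\cO(Y)$ has $(DN)$. The last assertion follows because $\dg\cO(X)=\dim X$ \cite[Corollary 4.4]{Pir}.
\end{proof}

\section{Bases and extension operators}
\label{sect:basis}

To split \eqref{For} we will lift the vectors of a basis one at a time. This requires a division theorem with estimates on all compact sets at once. In this section $C$ and $N$ denote constants that may depend on the compact set under consideration, but never on the index $\nu$. We fix a K\"ahler metric on $X$ and regard sections of the $\cP_i$ as vector-valued functions.

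\begin{prop}
\label{prop:div}
Let $P$ be a Forster resolution of $\cO(Y)$ over $\cO(X)$, and let $i\ge0$. Suppose that sequences $f_\nu\in d(P_{i+1})$ and $\lambda_\nu\ge2$ satisfy $\log\|f_\nu\|_K\le C\lambda_\nu$ for each compact $K\subset X$. Then there exist $g_\nu\in P_{i+1}$ with $dg_\nu=f_\nu$ and with the following property: for each compact $K$ there are a compact $K'$ and a number $N$ such that
\[
\|g_\nu\|_K\le\lambda_\nu^N(1+\|f_\nu\|_{K'})\quad\text{for all }\nu.
\]
\end{prop}
\begin{proof}
We omit the index $\nu$.

{\em Step 1: a weight.} Choose holomorphic vector fields $V_1,\dots,V_r$ spanning the tangent bundle of $X$. For a word $\alpha$ in the letters $1,\dots,r$, let $V^\alpha$ be the corresponding product. Let $K'$ be a compact neighborhood of $K$. Cauchy's inequality, applied on $k$ nested neighborhoods of $K$, gives $\|V^\alpha f\|_K\le (Ck)^k\|f\|_{K'}$ for $|\alpha|=k\ge1$. Hence
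\begin{equation}
\label{Sk}
S_k:=\sum_{|\alpha|=k}\frac{|V^\alpha f|^2}{k!^4}\le\frac{C^{k+1}}{k!^2}\|f\|_{K'}^2\quad\text{on }K.
\end{equation}
So $F=\bigl(1,(V^\alpha f/|\alpha|!^2)_\alpha\bigr)$ is a holomorphic map from $X$ to a Hilbert space. Put $W=\|F\|\ge1$. The function $\log W$ is smooth and plurisubharmonic, and on $K$ we have
\begin{equation}
\label{W}
|f|+|\nabla f|\le CW,\qquad W\le C(1+\|f\|_{K'}),\qquad |\nabla\log W|\le C\lambda^2.
\end{equation}
Only the last inequality needs proof. We have $\|V_jF\|^2\le\sum_kk^4S_k$. The terms with $k\le\lambda$ contribute at most $\lambda^4W^2$. For $k>\lambda$ we have $\|f\|_{K'}\le e^{Ck}$, so by \eqref{Sk} the remaining terms contribute at most a constant.

Call a sequence of bundle-valued forms $v=v_\nu$ {\em moderate} if for each compact $K$ there is $N$ with $\int_K|v|^2W^{-2}\le\lambda^N$. By \eqref{W} and the mean value inequality, it suffices to find a moderate holomorphic solution of $dg=f$.

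{\em Step 2: a solution near $Y$.} By \cite{DG,Siu}, $Y$ has a Stein neighborhood $U$ that can be identified with a neighborhood of the zero section in the normal bundle $\pi\colon\cN\to Y$. Choose a Hermitian metric on $\cN$ such that the tube $\{\xi\in\cN:|\xi|\le1\}$ lies in $U$ and is closed in $X$. Let $\cK=\bigwedge^\bullet\pi^*\cN^*$ be the Koszul complex, whose differential is contraction with $\xi$. Since $U$ is Stein, the resolutions $\cP$ and $\cK$ of $\cO_Y$ are homotopy equivalent over $U$. Fix holomorphic chain maps $a\colon\cP\to\cK$, $b\colon\cK\to\cP$ and a holomorphic homotopy $\tau$ with $1-ba=d\tau+\tau d$.

Sections of $\cK$ are holomorphic differential forms along the fibers of $\pi$. Let $\partial_\pi$ be the exterior derivative along the fibers, and let $m_t(\xi)=t\xi$. Cartan's formula for the Euler vector field shows that the boundary $af$ is the contraction of $\xi$ with $\int_0^1m_t^*\partial_\pi(af)\,dt/t$. Therefore
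\[
g^0=\tau f+b\int_0^1m_t^*\partial_\pi(af)\,\frac{dt}{t}
\]
is a holomorphic solution of $dg^0=f$ on $\{|\xi|<1\}$. Over a compact part of $Y$ and for $|\xi|\le\lambda^{-2}$, the first and third inequalities in \eqref{W} give
\begin{equation}
\label{g0}
|g^0(\xi)|\le C\sup_{0\le t\le1}W(t\xi)\le C'W(\xi).
\end{equation}

{\em Step 3: a smooth global solution.} On $X\setminus Y$ the complex of bundles $\cP$ is exact, so it has a smooth contracting homotopy $\sigma$. Using a partition of unity, we may assume that $\sigma=\tau+b\kappa a$ for $0<|\xi|\le1/2$, where $\kappa$ is exterior multiplication by $\langle\,\cdot\,,\xi\rangle/|\xi|^2$.

On $(0,j)$-forms with values in $\cP_k$ put $D=d+(-1)^k\dbar$, so that $D^2=0$. Then $D\sigma+\sigma D=1+R$, where $R=\pm\dbar\sigma$ is a nilpotent bundle map commuting with $D$. Thus $H=\sigma(1+R)^{-1}$ is a smooth bundle map on $X\setminus Y$ with $DH+HD=1$. Near $Y$ we have $|H|\le C|\xi|^{-N}$, locally uniformly.

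Take a smooth function $\chi_0$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $\chi=\chi_0(\lambda^2|\xi|)$, extended by zero outside the tube. The form $f-D(\chi g^0)=(1-\chi)f\pm(\dbar\chi)g^0$ is $D$-closed and vanishes for $|\xi|\le\lambda^{-2}/2$. Hence
\[
v=\chi g^0+H\bigl(f-D(\chi g^0)\bigr)
\]
satisfies $Dv=f$ on $X$, and it is moderate by \eqref{W} and \eqref{g0}. It is a finite sum of $(0,j)$-forms $v^j$ with values in $\cP_{i+1+j}$.

{\em Step 4: a holomorphic solution.} We use H\"ormander's theorem in the following form \cite[VIII.6]{Dem}. For each Hermitian holomorphic vector bundle on $X$ there is a smooth function $\psi_0$ with this property: if $\Phi$ is smooth and plurisubharmonic, and $v'$ is a $\dbar$-closed $(0,j)$-form, $j\ge1$, with values in the bundle and with $\int_X|v'|^2e^{-\Phi-\psi_0}\le1$, then $v'=\dbar u$ for some $u$ with $\int_X|u|^2e^{-\Phi-\psi_0}\le1$.

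Let $v'$ be moderate and $\dbar$-closed. Since $\lambda\ge2$, there is a smooth plurisubharmonic function $\psi$, independent of $\nu$, which grows so fast that $\int_X|v'|^2W^{-2}\lambda^{-\psi}e^{-\psi_0}\le1$ for all $\nu$. Taking $\Phi=2\log W+\psi\log\lambda$, we obtain a moderate solution of $\dbar u=v'$.

Suppose now that $j\ge1$ and that $v$ has no components beyond $v^j$. The equation $Dv=f$ gives $\dbar v^j=0$. So there is a moderate $(0,j-1)$-form $u$ such that $v-Du$ has no components beyond degree $j-1$. The form $v-Du$ is again a moderate solution, in the sense of distributions. After finitely many steps we reach a moderate section $g$ of $\cP_{i+1}$ with $Dg=f$. This means that $\dbar g=0$ and $dg=f$.
\end{proof}

The next lemma shows that the factors $\lambda_\nu^N$ do no harm.

\begin{lemma}
\label{lemma:basis}
Let $X$ be a Stein manifold, and let $(e_\nu)$ be a Schauder basis of $\cO(X)$. Normalize it so that $\|e_\nu\|_{K_0}=1$, where $K_0$ is a compact set with nonempty interior. Then there are numbers $\lambda_\nu\ge2$ such that, for each compact $K$ and each $N$, there exist $C$ and a compact $K'$ with
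\[
\log\|e_\nu\|_K\le C\lambda_\nu,\qquad \lambda_\nu^N\|e_\nu\|_K\le C\|e_\nu\|_{K'}.
\]
\end{lemma}
\begin{proof}
Let $e_\nu^*$ be the coefficient functionals. By the Dynin--Mityagin theorem \cite[28.12]{MV}, the norms
\begin{equation}
\label{abs}
|f|_K=\sum_\nu|e_\nu^*(f)|\,\|e_\nu\|_K\qquad(K\supset K_0)
\end{equation}
define the topology of $\cO(X)$. Property $(\Omega)$ provides a compact $K_1\supset K_0$ such that, for each $K$, the dual norms satisfy $|y|_{K_1}^*\le C(|y|_{K_0}^*)^r(|y|_K^*)^{1-r}$ with some $r\in(0,1)$. For $y=e_\nu^*$ this reads $\|e_\nu\|_K^{1-r}\le C\|e_\nu\|_{K_1}$. So the first inequality holds with $\lambda_\nu=2+\log\|e_\nu\|_{K_1}$.

For the second, we may assume that $K\supset K_1$. By the two-constants theorem there are $K'$ and $\theta\in(0,1)$ such that $\|f\|_K\le\|f\|_{K_0}^{1-\theta}\|f\|_{K'}^\theta$ for all $f\in\cO(X)$. Hence $\|e_\nu\|_{K'}\ge\|e_\nu\|_K\,e^{(1/\theta-1)(\lambda_\nu-2)}$.
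\end{proof}

\begin{theorem}
\label{thm:basis}
Let $X$ be a Stein manifold such that $\cO(X)$ has a Schauder basis, and let $Y\subset X$ be a closed submanifold. Then $\pdh_{\cO(X)}\cO(Y)=\codim_XY$ if and only if there exists an extension operator for $Y\subset X$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:crit}, it remains to show that \eqref{For} is admissible if an extension operator exists.

First, every continuous linear map $T\colon\cO(X)\to d(P_{i+1})$ lifts to $P_{i+1}$. Indeed, take $e_\nu$ and $\lambda_\nu$ as in Lemma~\ref{lemma:basis}, and apply Proposition~\ref{prop:div} to $f_\nu=Te_\nu$. For each $K$ there are compact sets $K',K''\supset K_0$ with
\[
\|g_\nu\|_K\le C\lambda_\nu^N\|e_\nu\|_{K'}\le C'\|e_\nu\|_{K''}.
\]
By \eqref{abs}, $f\mapsto\sum_\nu e_\nu^*(f)g_\nu$ is a continuous lifting of $T$. The same lifting property then holds for maps defined on a complemented subspace of $\cO(X)^r$.

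The restriction map factors through $P_0\to\cO(Y)$. So the extension operator gives a continuous linear section of the latter map, and $d(P_1)$ is complemented in $P_0$. If $d(P_{i+1})$ is complemented in $P_i$, then it is complemented in some $\cO(X)^r$, and its identity map lifts to $P_{i+1}$. Hence $d(P_{i+2})$ is complemented in $P_{i+1}$. Induction completes the proof.
\end{proof}

\begin{corollary}
\label{cor:db}
Let $X$ be a Stein manifold such that $\cO(X)$ has a Schauder basis. Then $\dg\cO(X)=\db\cO(X)=\dim X$. In particular, this holds for all hyperconvex Stein manifolds and all pseudoconvex Reinhardt domains.
\end{corollary}
\begin{proof}
By \eqref{abs}, the vectors $e_\mu\otimes e_\nu$ form a basis of $\cO(X)\Ptens\cO(X)=\cO(X\times X)$. The map $f\mapsto f\otimes1$ is an extension operator for the diagonal, so $\db\cO(X)=\dim X$. Applying \eqref{lower} to a point gives $\dg\cO(X)\ge\dim X$. For a Reinhardt domain, the Laurent monomials holomorphic on it form a basis.
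\end{proof}

\section{A Hartogs domain of infinite global dimension}
\label{sect:counter}

The domain will be defined by a subharmonic function with two generations of narrow wells. Each well of the first generation is shallow and carries infinitely many deep wells on its slope.

Let $I=\{(j,i):j\ge1,\ i\ge0\}$. Fix a sequence $(t_j)$ in $\{1/2,1/3,\dots\}$ that takes each of these values infinitely often. To each $m\in I$ we assign a point $a_m\in\DD$, a depth $c_m>0$ and a rational mass $\delta_m>0$.

For $q=(j,0)$, put $a_q=4^{-j}$ and $c_q=t_j$. Choose $\delta_q$ so small that
\[
\rho_j:=e^{-t_j^2/\delta_q}\le1/4,\qquad \delta_q\log4^{j+1}\le\min(t_j^2,2^{-j}).
\]
For $p=(j,i)$ with $i\ge1$, put $a_p=4^{-j}(1+\rho_je^{\sqrt{-1}/i})$ and $c_p=1$. Choose $\delta_p\le2^{-i}\delta_{(j,0)}$ so small that
\begin{equation}
\label{deltap}
\delta_p\log|1-a_{(j,i')}/a_p|\ge-2^{-i-j}\qquad(i'\ge1,\ i'\ne i).
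\end{equation}
This is possible because the points $a_{(j,i')}$ do not accumulate at $a_p$. Define
\[
u_m(z)=\max\bigl(\delta_m\log|1-z/a_m|,\,-c_m\bigr),\qquad \varphi=\sum_{m\in I}u_m .
\]

For $m=(j,i)$ we have $u_m\le\gamma_m:=\delta_m\log(1+1/|a_m|)\le2^{-i-j}$ on $\DD$. For a finite set $S\subset I$ put
\[
\varphi_S=\sum_{m\in S}u_m+\sum_{m\notin S}\gamma_m .
\]
These continuous subharmonic functions decrease to $\varphi$ as $S$ increases. So $\varphi$ is subharmonic on $\DD$, and $\varphi(0)=0$. On the disc $\{|z|\le\varrho\}$, the sum of any subfamily of the $u_m$ is at most
\[
\omega(\varrho)=\sum_{m\in I}\delta_m\log(1+\varrho/|a_m|).
\]
By dominated convergence, $\omega(\varrho)\to0$ as $\varrho\to0$.

Now let
\begin{align*}
G&=\{(z,w)\in\DD\times\CC:\ |w|<3,\ |w|e^{\varphi(z)}<1\},\\
Z&=\{(z,w,\zeta)\in\CC^3:\ (z,w)\in G,\ (z,\zeta)\in G\}.
\end{align*}
Both are bounded, contractible, pseudoconvex Hartogs domains. We identify $Z$ with the hyperplane section $\{z=z'\}$ of $G\times G$, and we make $\cO(Z)$ an $\cO(G)$-module via the projection $(z,w,\zeta)\mapsto(z,w)$.

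\begin{theorem}
\label{thm:main}
We have $\pdh_{\cO(G)}\cO(Z)=\infty$. Consequently,
\[
\dg\cO(G)=\db\cO(G)=\infty.
\]
\end{theorem}

We first record the properties of the wells that the proof needs.

\begin{lemma}
\label{lemma:wells}
Let $q=(j,0)$, $p=(j,i)$ with $i\ge1$, and $t=t_j$.
\begin{enumerate}
\item[(i)] For every finite $S\subset I\setminus\{p,q\}$,
\[
\sum_{m\in S}\delta_m\log|1-a_p/a_m|\ge-2^{-j}-2\omega(|a_p|).
\]
\item[(ii)] If $k\delta_q$ and $k\delta_p$ are positive integers, then there are polynomials $\alpha,\beta$ with $\alpha+\beta=1$ and
\[
|\alpha|\le e^{k(u_q+4t^2)},\qquad|\beta|\le e^{k(u_p+4t^2)}\quad\text{on }\DD.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{deltap}, the indices $m=(j,i')$ contribute at least $-2^{-j}$. For the other indices, $x=|a_p/a_m|$ satisfies $x\ge12/5$ or $x\le5/12$. In the first case the term is nonnegative. In the second it is at least $\delta_m\log(1-x)\ge-2\delta_m\log(1+x)$.

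(ii) Put $\mu=k\delta_q$, $\nu=k\delta_p$ and $b=|a_p-a_q|=4^{-j}\rho_j$. Expand
\[
1=(a_p-a_q)^{-\mu-\nu}\bigl((z-a_q)+(a_p-z)\bigr)^{\mu+\nu}
\]
by the binomial formula. Let $\alpha$ be the sum of the terms in which $z-a_q$ has exponent at least $\mu$, and let $\beta$ be the sum of the others. On $\DD$ we have
\[
|\alpha|\le|z-a_q|^\mu(4/b)^{\mu+\nu},\qquad|\beta|\le|z-a_p|^\nu(4/b)^{\mu+\nu}.
\]
It remains to note that $|z-a_m|^{\delta_m}\le e^{u_m(z)}$, and that
\[
(\mu+\nu)\log(4/b)\le2k\delta_q\bigl(\log4^{j+1}-\log\rho_j\bigr)\le4t^2k.\qedhere
\]
\end{proof}

Put $A=\cO(G)$, and let $B_n=\cO(G^{n+1}\times Z)$ be the bar resolution of $\cO(Z)$. Assume, contrary to Theorem~\ref{thm:main}, that $\pdh_A\cO(Z)\le d-2$ for some integer $d\ge2$. Then $B$ is homotopy equivalent to a complex that vanishes in degree $d-1$. So there are $A$-module morphisms $h\colon B_{d-1}\to B_d$ and $h'\colon B_{d-2}\to B_{d-1}$ with
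\begin{equation}
\label{homotopy}
\partial h+h'\partial=1\quad\text{on }B_{d-1}.
\end{equation}
We will apply $h$ to tensors whose factors have high degree in $w$. Informally, Lemma~\ref{lemma:comb} says that $h$ must break some of these factors apart, and Lemma~\ref{lemma:anal} says that a continuous operator cannot do so.

For a positive integer $L$ put
\[
k_r=3^rL\quad(1\le r\le d),\qquad k_T=\sum_{r\in T}k_r\quad(T\subset\{1,\dots,d\}),\qquad K=\sum_{r=1}^dk_r .
\]
The ratio $\eta=L/K$ depends only on $d$, and the $k_T$ are distinct multiples of $3L$. Given polynomials $f=(f_1,\dots,f_d)$ in $z$, let
\[
F_r=f_r(z)w^{k_r}\in A,\qquad \tilde F_r=f_r(z)w^{k_r-L}\zeta^L\in\cO(Z),
\]
and let
\[
c(f)=\sum_{\sigma}\sgn(\sigma)\;1\otimes F_{\sigma(1)}\otimes\dots\otimes F_{\sigma(d-1)}\otimes\tilde F_{\sigma(d)}\in B_{d-1},
\]
where $\sigma$ runs over the permutations of $\{1,\dots,d\}$.

Let $\Gamma_n$ be the set of all $l=(l_0,\dots,l_{n+1})\in\Z_+^{n+2}$ with $\sum l_i=K$ and $l_{n+1}\ge L$. For $b\in B_n$ and $l\in\Gamma_n$, let $b_l\in\cO(\DD^{n+2})$ be the coefficient of
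\[
w_0^{l_0}\cdots w_n^{l_n}\,w_{n+1}^{l_{n+1}-L}\zeta^L
\]
in the Taylor expansion of $b$ with respect to $w_0,\dots,w_{n+1},\zeta$. For $l\in\Gamma_d$ put
\[
H_l(f;z_0,\dots,z_{d+1})=\bigl(h\,c(f)\bigr)_l(z_0,\dots,z_{d+1}).
\]
This is multilinear in $f_1,\dots,f_d$. For $J\subset\{0,\dots,d+1\}$ write $l_J=\sum_{i\in J}l_i$. We call $l\in\Gamma_d$ {\em regular} if for each $J$ there is $T$ with $|l_J-k_T|<L$, and {\em irregular} otherwise.

\begin{lemma}
\label{lemma:comb}
For all $L$, all $f$ and all $a\in\DD$,
\[
\prod_{r=1}^d|f_r(a)|\le(d+1)\sum_{l\ \mathrm{irregular}}|H_l(f;a,\dots,a)|.
\]
\end{lemma}
\begin{proof}
Let $\Gamma'$ be the set of all $l\in\Gamma_{d-1}$ such that
\[
|(l_0+\dots+l_i)-(k_1+\dots+k_i)|<L\qquad(0\le i\le d-1).
\]
Define a functional on $B_{d-1}$ by $\Theta(b)=\sum_{l\in\Gamma'}b_l(a,\dots,a)$. The term of $c(f)$ indexed by $\sigma$ has multidegree $(0,k_{\sigma(1)},\dots,k_{\sigma(d)})$, which lies in $\Gamma'$ only for the identity permutation. Hence $\Theta(c(f))=\prod_rf_r(a)$.

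Since $F_rF_s$ and $F_r\tilde F_s$ are symmetric in $r$ and $s$, all faces in $\partial c(f)$ cancel except the zeroth. Thus $\partial c(f)\in w^LB_{d-2}$, and so $h'\partial c(f)\in w^LB_{d-1}$. The functional $\Theta$ vanishes on this submodule, because $l_0<L$ on $\Gamma'$. Now \eqref{homotopy} gives
\[
\prod_rf_r(a)=\Theta(\partial h\,c(f))=\sum_{l\in\Gamma_d}e(l)\,H_l(f;a,\dots,a),
\]
where $e(l)$ is the sum of $(-1)^i$ over those $i\in\{0,\dots,d\}$ for which
\[
\partial_il:=(l_0,\dots,l_i+l_{i+1},\dots,l_{d+1})\in\Gamma'.
\]
Clearly $|e(l)|\le d+1$. It remains to show that $e(l)=0$ for regular $l$.

For $0\le i\le d$, let $T_i$ be the unique set with $|l_0+\dots+l_i-k_{T_i}|<L$. For $i<d$ choose also $U$ with $|l_{i+1}-k_U|<L$. The number $k_{T_i}+k_U-k_{T_{i+1}}$ is a multiple of $3L$ of modulus less than $3L$, so it is zero. By the uniqueness of ternary expansions, $T_i\subset T_{i+1}$. Moreover, $T_d\ne\{1,\dots,d\}$, because $l_{d+1}\ge L$.

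Passing from $l$ to $\partial_il$ deletes the $i$th partial sum. Hence $\partial_il\in\Gamma'$ if and only if deleting $T_i$ from $T_0\subset\dots\subset T_d$ leaves the chain
\[
\varnothing\subset\{1\}\subset\dots\subset\{1,\dots,d-1\}.
\]
This is a maximal chain of proper subsets of $\{1,\dots,d\}$. So if such an $i$ exists, then $(T_0,\dots,T_d)$ is this chain with one term repeated. In that case exactly two consecutive values of $i$ contribute to $e(l)$, and they cancel.
\end{proof}

\begin{lemma}
\label{lemma:anal}
There exist $a\in\DD$, $\eps>0$ and $C>0$ with the following property. For infinitely many $L$ there are polynomials $f_1,\dots,f_d$ such that
\[
\prod_{r=1}^d|f_r(a)|\ge e^{-3\eps K}
\]
and $|H_l(f;a,\dots,a)|\le Ce^{-4\eps K}$ for all irregular $l\in\Gamma_d$.
\end{lemma}
\begin{proof}
{\em Step 1: continuity of $h$.} For a polynomial $g$ and a finite set $S\subset I$, put $\|g\|_{k,S}=\sup_{\DD}|g|e^{-k\varphi_S}$. The open sets $G_S=\{(z,w)\in G:|w|e^{\varphi_S(z)}<1\}$ increase with $S$ and cover $G$. So each compact subset of $G$ lies in one of them. If $(z,w)$ and $(z,\zeta)$ belong to $G_S$, then $|F_r|$ and $|\tilde F_r|$ are at most $\|f_r\|_{k_r,S}$.

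Hence the continuity of $h$ and Cauchy's inequalities give the following. For each compact $Q\subset G$ there are a finite $S\subset I$ and a constant $C$, independent of $L$, $l$ and $f$, such that
\begin{equation}
\label{cont}
|H_l(f;z_0,\dots,z_{d+1})|\prod_{i=0}^{d+1}R_i^{l_i}\le C\prod_{r=1}^d\|f_r\|_{k_r,S}
\end{equation}
whenever all the discs $\{z_i\}\times\{|w|\le R_i\}$ lie in $Q$. We then say that $S$ {\em controls} $Q$. Any larger finite set controls $Q$ as well.

{\em Step 2: the choice of two wells.} Fix $t\in\{1/2,1/3,\dots\}$ with $6t\le\eta$, and put $\eps=t^3/5$. Choose $\varrho\in(0,1)$ with $\omega(\varrho)<\eps$. The compact set
\[
Q_1=\{|z|\le\varrho\}\times\{|w|\le e^{-\eps}\}
\]
lies in $G$. Let $S_1$ control it.

Next choose $q=(j,0)\notin S_1$ with $t_j=t$, $2^{-j}\le\eps$ and $2a_q\le\varrho$. The closed disc
\[
\Delta=\{z:\delta_q\log|1-z/a_q|\le-t\}
\]
lies in $\{|z|<\varrho\}$, and $\varphi<-t+\eps$ on $\Delta$. So
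\[
Q_2=Q_1\cup\bigl(\Delta\times\{|w|\le e^{t-\eps}\}\bigr)
\]
is a compact subset of $G$. Let $S_2\supset S_1\cup\{q\}$ control it.

Finally choose $p=(j,i)\notin S_2$ with the same $j$ and with $i\ge1$, and put $a=a_p$. Then $|a|<\varrho$, $\varphi(a)<-1+\eps$, and
\begin{equation}
\label{slope}
\delta_q\log|1-a/a_q|=-t^2.
\end{equation}
In particular, $a\notin\Delta$. Let $S_3\supset S_2\cup\{p\}$ control the compact set
\[
Q_3=Q_1\cup\bigl(\{a\}\times\{|w|\le e^{1-\eps}\}\bigr)\subset G.
\]
From now on, $C$ is a constant for which \eqref{cont} holds for all three pairs $(Q_n,S_n)$.

{\em Step 3: the polynomials.} Let $L$ be any common multiple of the denominators of the $\delta_m$, $m\in S_3$. Put $S=S_3\setminus\{p,q\}$ and
\[
f_r(z)=\prod_{m\in S}(1-z/a_m)^{\delta_mk_r}.
\]
Lemma~\ref{lemma:wells}(i) gives $\prod_r|f_r(a)|\ge e^{-3\eps K}$.

We have $|f_r|\le e^{k_r\psi}$, where $\psi=\sum_{m\in S}u_m$. Since $S_1\subset S$ and $S_2\subset S\cup\{q\}$,
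\[
\psi\le\varphi_{S_1},\qquad\psi+u_q\le\varphi_{S_2},\qquad\psi+u_q+u_p\le\varphi_{S_3}.
\]
Write $1=\alpha_r+\beta_r$ as in Lemma~\ref{lemma:wells}(ii), with $k=k_r$. Using $u_q\ge-t$ and $-1\le u_p\le\eps$, we obtain $\|f_r\|_{k_r,S_1}\le1$ and
\begin{align}
\label{S2}
\|\alpha_rf_r\|_{k_r,S_2}&\le e^{4t^2k_r},&\|\beta_rf_r\|_{k_r,S_2}&\le e^{(t+\eps+4t^2)k_r},\\
\label{S3}
\|\alpha_rf_r\|_{k_r,S_3}&\le e^{(1+4t^2)k_r},&\|\beta_rf_r\|_{k_r,S_3}&\le e^{(t+4t^2)k_r}.
\end{align}

{\em Step 4: an estimate on $\Delta$.} Let $l$ be irregular, and choose $J$ such that $|l_J-k_T|\ge L$ for all $T$. Define $\Psi\in\cO(\DD)$ by
\[
\Psi(z)=H_l(f;z_0,\dots,z_{d+1}),\quad\text{where }z_i=z\text{ for }i\in J,\ z_i=a\text{ for }i\notin J.
\]
By multilinearity, $\Psi=\sum_T\Psi_T$, where $\Psi_T$ is obtained by replacing $f_r$ with $\beta_rf_r$ for $r\in T$ and with $\alpha_rf_r$ for $r\notin T$. Let $z\in\Delta$. Recall that $L=\eta K\ge6tK$, and note that $2\eps\le t^2$.

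If $k_T\le l_J-L$, apply \eqref{cont} to $Q_2$, with $R_i=e^{t-\eps}$ for $i\in J$ and $R_i=e^{-\eps}$ for $i\notin J$. By \eqref{S2},
\begin{align*}
\log\frac{|\Psi_T(z)|}{C}&\le t(k_T-l_J)+(4t^2+2\eps)K\\
&\le(-6t^2+5t^2)K=-t^2K.
\end{align*}
If $k_T\ge l_J+L$, apply \eqref{cont} to $Q_3$, with $R_i=e^{-\eps}$ for $i\in J$ and $R_i=e^{1-\eps}$ for $i\notin J$. By \eqref{S3},
\begin{align*}
\log\frac{|\Psi_T(z)|}{C}&\le(K-k_T)-(K-l_J)+(t+4t^2+\eps)K\\
&\le(-5t+5t^2)K\le-t^2K.
\end{align*}
Therefore $|\Psi|\le2^dCe^{-t^2K}$ on $\Delta$.

{\em Step 5: from $\Delta$ to $a$.} Applying \eqref{cont} to $Q_1$ gives $|\Psi|\le Ce^{\eps K}$ on $\{|z|\le\varrho\}$. The function
\[
\log|\Psi(z)|-tK\delta_q\log|1-z/a_q|
\]
is subharmonic on $\DD\setminus\{a_q\}$, or identically $-\infty$. On $\partial\Delta$ it is at most $\log(2^dC)$, by Step 4. On the circle $|z|=\varrho$ we have $|1-z/a_q|\ge1$, so there it is at most $\log C+\eps K$. The point $a$ lies between these two circles. By the maximum principle and \eqref{slope},
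\[
|H_l(f;a,\dots,a)|=|\Psi(a)|\le2^dCe^{(\eps-t^3)K}=2^dCe^{-4\eps K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\Gamma_d$ has at most $(K+1)^{d+2}$ elements. So Lemmas~\ref{lemma:comb} and~\ref{lemma:anal} give $e^{\eps K}\le C(d+1)(K+1)^{d+2}$ for arbitrarily large $K$, which is impossible. Hence \eqref{homotopy} holds for no $d$, and $\pdh_{\cO(G)}\cO(Z)=\infty$.
\end{proof}

\begin{corollary}
\label{cor:all}
For each $n\ge2$ there is a bounded domain of holomorphy $X\subset\CC^n$ with $\dg\cO(X)=\db\cO(X)=\infty$. For each $m\ge1$ there are a bounded domain of holomorphy $X\subset\CC^{m+3}$ and a closed submanifold $Y\subset X$ of codimension $m$ such that
\[
\wdh_{\cO(X)}\cO(Y)=m,\qquad\pdh_{\cO(X)}\cO(Y)=\infty.
\]
\end{corollary}
\begin{proof}
Since $\cO(G\times X')=\cO(G)\Ptens\cO(X')$, every projective $\cO(G\times X')$-module is projective over $\cO(G)$. So restricting a module to $\cO(G)$ does not increase its projective dimension. For the first assertion, take $X=G\times\DD^{n-2}$ and let $\cO(X)$ act on $\cO(Z)$ through restriction to $G\times\{0\}$. For the second, take $X=G\times G\times\DD^{m-1}$ and $Y=Z\times\{0\}$, and use \eqref{lower}.
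\end{proof}

\begin{corollary}
\label{cor:nobasis}
The Fr\'echet space $\cO(G)$ has no Schauder basis.
\end{corollary}
\begin{proof}
Compare Theorem~\ref{thm:main} with Corollary~\ref{cor:db}.
\end{proof}

\begin{remark}
The bound $n\ge2$ in Corollary~\ref{cor:all} is optimal. If $\dim X=1$, then the ideal sheaf of the diagonal in $X\times X$ is locally free. The resulting Forster resolution of length one is split by $f\mapsto f\otimes1$, so \eqref{Hel} holds. Note also that the basis assumption in Theorem~\ref{thm:basis} cannot be omitted: the diagonal of $G\times G$ has an extension operator, while $\db\cO(G)=\infty$.
\end{remark}

Our results do not describe the finite values above the codimension that the projective dimension can take. In particular, we leave the following question open.

\begin{problem}
Is there a Stein manifold $X$ with $\dim X<\db\cO(X)<\infty$?
\end{problem}

\end{document}
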